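\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{subsection}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Van}{\operatorname{Van}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title[Good filtrations and the Steinberg module]
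{\bf On good filtrations for $\bf{St\otimes L(\lambda)}$: counterexamples in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the tensor product of the Steinberg module with a simple module of restricted highest weight need not have a good filtration. There are counterexamples for $SL_n$ in every characteristic $p$; for $p\geq 5$ it is enough that $n\geq 4p-2$. This disproves the direction of Donkin's $(p,r)$-Filtration Conjecture that had remained open, and shows that a lower bound on $p$ for its validity has to grow linearly with the Coxeter number. Along the way we prove that Donkin's Tilting Module Conjecture fails for $SL_{2p}$ when $p$ is odd, and for $SL_8$ when $p=2$.
\end{abstract}

\thanks{2020 {\em Mathematics Subject Classification.} Primary 20G05; Secondary 20C08, 20G43}
\maketitle

\section{Introduction}

\subsection{} Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$, with Coxeter number $h$. For a dominant weight $\lambda$, write $L(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ for the simple, induced and indecomposable tilting modules of highest weight $\lambda$. Let $X_r$ be the set of $p^r$-restricted weights, and let $\St_r=L((p^r-1)\rho)$. A filtration of a $G$-module is {\em good} if its sections are induced modules. It is a {\em good $(p,r)$-filtration} if its sections have the form $L(\lambda_0)\otimes\nabla(\lambda_1)^{(r)}$ with $\lambda_0\in X_r$.

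In 1990 Donkin conjectured that $M$ has a good $(p,r)$-filtration exactly when $\St_r\otimes M$ has a good filtration. Bendel, Nakano, Pillen and Sobaje \cite{BNPSc} showed that the second property does not imply the first. The remaining implication is the subject of the paper of Kildetoft and Nakano \cite{KN}. By \cite[Theorem 5.2.1]{KN} it is equivalent to the following statement.

\begin{conjecture}\label{C:filt} For every $\lambda\in X_r$, the module $\St_r\otimes L(\lambda)$ has a good filtration.
\end{conjecture}

Andersen \cite{And}, and later Kildetoft and Nakano \cite[Theorem 5.3.1]{KN}, proved this for $p\geq 2h-2$. The best general bound known is $p\geq 2h-4$ \cite{BNPSt}. That paper also treats all groups of rank two and almost all fundamental weights. To our knowledge, no counterexample has been found for any group or prime.

Conjecture~\ref{C:filt} would follow from Donkin's Tilting Module Conjecture \cite[Theorem 9.4.1]{KN}.

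\begin{conjecture}\label{C:TMC} For every $\lambda\in X_r$, the module $T((p^r-1)\rho+\lambda)$ is indecomposable over the Frobenius kernel $G_r$.
\end{conjecture}

This too holds for $p\geq 2h-4$ \cite{BNPS3}. It is known to fail, with $p=2$ or $3$, in every type other than $A_n$ and $B_2$ \cite{BNPSc,BNPS2}. In type $A$ it has recently been conjectured to hold for all primes \cite[\S4.2]{BNPS4}.

\subsection{} In this paper we disprove both conjectures in type $A$, for every prime. Define integers $m$, $n_p$ and $s_p$ by the following table.
\begin{equation}\label{E:table}
\begin{array}{c|ccc}
 & m & n_p & s_p\\ \hline
p=2 & 4 & 30 & 14\\
p=3 & 3 & 16 & 8\\
p\geq 5 & p & 4p-2 & p+2
\end{array}
\end{equation}

\begin{theorem}\label{T:main} Let $G=SL_n$ with $n\geq n_p$, and let $\lambda=(p-1)\rho-\omega_{s_p}\in X_1$. Then $\St_1\otimes L(\lambda)$ does not have a good filtration.
\end{theorem}

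\begin{theorem}\label{T:TMC} Conjecture~\ref{C:TMC} fails, with $r=1$, for $SL_n$ whenever $n\geq 2m$. In particular it fails for $SL_{2p}$ if $p$ is odd, and for $SL_8$ if $p=2$.
\end{theorem}

It follows that Conjecture~\ref{C:filt} fails for every $p$ and $r$ in each classical type of rank at least $n_p$ (Corollary~\ref{C:classical}). Theorem~\ref{T:main} also determines the order of growth of the best possible bound in terms of $h$. For $G=SL_h$ and $p\geq5$, Conjecture~\ref{C:filt} is true if $p\geq 2h-4$ and false if $p\leq (h+2)/4$.

We do not decide the primes between these two bounds. All of our examples have $p<h$, so the conjecture of \cite[\S4.4]{BNPS4} that Conjecture~\ref{C:TMC} holds for $p\geq h$ remains open.

The proof has two steps. First we construct a summand of $\St_1\otimes V^{\otimes d}$, where $V$ is the natural module, which contains $\St_1\otimes\Lambda^3V$ as a summand over $G_1$ but contains no module $\St_1\otimes\Lambda^3V\otimes T(\sigma)^{(1)}$ as a summand over $G$. Both assertions come down to evaluating one linear form on a module for a quiver Hecke algebra. The form takes the value $\pm1$ on certain vectors permuted by a symmetric group. Its values on invariant vectors are integral combinations of $m$ and $\binom m2$, and so vanish in $k$. This gives Theorem~\ref{T:TMC} (Sections~\ref{S:KLR}--\ref{S:tilting}).

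In the second step (Section~\ref{S:donkin}) we embed this example as a Levi factor of a larger group. There Conjecture~\ref{C:filt} would force the $G_1$-summand to split off over $G$.

Several of the tools are borrowed. The passage to Hecke algebras uses the functor of Arakawa and Suzuki \cite{AS}, the isomorphism of Brundan and Kleshchev \cite{BK}, and an argument of Evseev \cite{Ev}. The module that we study is induced from imaginary modules of the kind investigated by Kleshchev and Muth \cite{KM}. Detecting summands by evaluating a pairing modulo $p$ follows the method of intersection forms (see \cite{Wi}). Splitting off summands by means of projectivity in a truncated category goes back to Jantzen \cite[II.11.11]{Jan}, and is developed in \cite{So,BNPS3}.

\section{Preliminaries}

\subsection{Notation} Until Section~\ref{SS:other} we take $G=GL_n$. Neither conjecture is affected by passing between $GL_n$ and $SL_n$. All $G$-modules and $G_1T$-modules are finite-dimensional.
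\begin{itemize}
\item $T$: the diagonal torus, with weight lattice $X=\mathbb Z^n$, dominance order $\leq$ and Weyl group $W$, whose longest element is $w_0$.
\item $|x|$: the sum of the coordinates of $x\in X$.
\item $\rho=(n-1,\dots,1,0)$ and $\omega_s=(1^s,0^{n-s})$.
\item $V$: the natural module, with standard basis $v_1,\dots,v_n$.
\item $\mathfrak n^-$: the Lie algebra of strictly lower triangular matrices.
\item $\St=L((p-1)\rho)$.
\item $T[x]=T((p-1)\rho+x)$, for $x$ dominant.
\item $Q[y]$: the indecomposable projective $G_1T$-module with highest weight $(p-1)\rho+y$, for $y\in X$. Thus $Q[y+p\mu]\cong Q[y]\otimes p\mu$.
\item $\mult(x,y)$: the multiplicity of $Q[y]$ as a $G_1T$-summand of $T[x]$.
\item $\Sigma_d$: the symmetric group on $d$ letters.
\item $m$, $n_p$, $s_p$: as in \eqref{E:table}. Note that $m\geq3$, and that $p$ divides both $m$ and $\binom m2$.
\end{itemize}

\subsection{The Steinberg module}\label{SS:St} We use the following facts from \cite[II.3.19, II.10.5, II.11, II.E]{Jan}.

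The functor $M\mapsto \St\otimes M^{(1)}$ is an equivalence onto a sum of blocks, and it takes Weyl and induced modules to Weyl and induced modules. Hence $\Hom_{G_1}(\St,-)^{(-1)}$ preserves tilting modules. Tensor products of tilting modules are tilting.

Projective $G_1T$-modules are injective, are free over the restricted enveloping algebra of $\mathfrak n^-$, and are determined by their characters. If $y$ is restricted, then $Q[y]$ has socle $L((p-1)\rho+w_0y)$ and its character is $W$-invariant.

The indecomposable tilting modules which are projective over $G_1$ are the $T[x]$, and $T[x]$ is a summand of $\St\otimes T(x)$. If $x$ is restricted and $T[x]$ is indecomposable over $G_1$, then Donkin's formula states that
\begin{equation}\label{E:donkin}
T[x+p\sigma]\cong T[x]\otimes T(\sigma)^{(1)}\qquad\text{for all dominant }\sigma.
\end{equation}

\begin{lemma}\label{L:minuscule} Let $1\leq s<n$. Then $\St\otimes\Lambda^sV\cong T[\omega_s]$, and this module restricts to $Q[\omega_s]$.
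\end{lemma}

\begin{proof} The module $Q[\omega_s]$ is a $G_1T$-summand of $\St\otimes\Lambda^sV$. The quotient $\ch Q[\omega_s]/\ch\St$ is $W$-invariant, has non-negative coefficients and involves $e^{\omega_s}$. Since the weights of $\Lambda^sV$ form a single orbit, the summand is the whole module.
\end{proof}

\subsection{Levi subgroups} The multiplicities $\mult(x,y)$ can be compared in different ranks.

\begin{lemma}\label{L:levi} Let $x,y\in\mathbb Z^n$, with $x$ dominant and $|x|=|y|$. Suppose that $x$ and $y$ agree outside an interval of $n'$ coordinates, and let $x',y'\in\mathbb Z^{n'}$ be their restrictions to this interval. Then $\mult(x,y)$ equals the multiplicity $\mult(x',y')$ for $GL_{n'}$.
\end{lemma}

\begin{proof} Let $L$ be the Levi subgroup attached to the interval. Truncate $T[x]$ to the weight spaces whose weights differ from $(p-1)\rho+x$ by an element of the root lattice of $L$. By \cite[Proposition 1.5]{Don}, the result is the indecomposable tilting $L$-module with the same highest weight. A summand $Q[z]$ of $T[x]$ truncates to zero unless $x-z$ lies in the root lattice of $L$. In that case it truncates to the indecomposable projective $L_1T$-module with the same highest weight (\cite[Proposition 2.7]{Don}, \cite[\S2.5]{BNPS2}). On the interval, $\rho$ differs from the corresponding weight of $GL_{n'}$ by a multiple of the determinant, so the claim follows.
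\end{proof}

\subsection{Modules with two columns} Suppose that $n\geq n_p$. Let $\mathcal C$ be the category of $G$-modules all of whose weights $\mu$ lie in $\{0,1,2\}^n$ and satisfy $|\mu|=n_p$. Its dominant weights are the partitions
$$\tau_c=(2^{(n_p-c)/2},1^c),\qquad c=0,2,\dots,n_p.$$

\begin{proposition}\label{P:twocol} If $c\leq 2m$, then $T(\tau_c)$ is injective and projective in $\mathcal C$.
\end{proposition}

\begin{proof} Let $\mathcal C'$ be the category of $SL_2$-modules whose weights are even and at most $n_p$. By \cite[\S3]{Don} and \cite[\S4.2, A4]{Don2}, the categories $\mathcal C$ and $\mathcal C'$ are Ringel dual. More precisely, $\Hom_G(\Lambda^{n_p}(V\otimes k^2),-)$ is an equivalence from the modules with a good filtration in $\mathcal C$ to the modules with a Weyl filtration in $\mathcal C'$. It matches injective modules with tilting modules, and it sends $T(\tau_c)$ to the projective cover $P(c)$ of $L(c)$ in $\mathcal C'$. So $T(\tau_c)$ is injective if $P(c)$ is tilting. It is then also projective, by contravariant duality.

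Put $e=4$ if $p=2$, $e=2$ if $p=3$, and $e=1$ otherwise. Write $c=c_0+p^ec_1$ with $0\leq c_0<p^e$. Then $c_1=0$ if $p\leq3$, and $c_1\leq2$ if $p\geq5$. The $SL_2$-module
$$P=T(2p^e-2-c_0)\otimes L(c_1)^{(e)}$$
is tilting and lies in $\mathcal C'$. Its first factor restricts to the projective cover of $L(c_0)$ over the $e$th Frobenius kernel \cite[II.E.9]{Jan}. If $c'=c_0'+p^ec_1'\leq n_p$ with $0\leq c_0'<p^e$, the Lyndon--Hochschild--Serre spectral sequence therefore gives
$$\Ext^i_{SL_2}(P,L(c'))\cong\begin{cases}\Ext^i_{SL_2}(L(c_1),L(c_1'))&\text{if }c_0'=c_0,\\ 0&\text{otherwise.}\end{cases}$$
In every case $c_1,c_1'\leq p-1$, so $L(c_1)$ and $L(c_1')$ are tilting. Hence these groups vanish for $i>0$, and $P=P(c)$.
\end{proof}

\section{Quiver Hecke algebras}\label{S:KLR}

\subsection{} A {\em word} is a sequence $\bj=(j_1,\dots,j_d)$ of elements of $\mathbb Z/p$. Let $\alpha_c$, for $c\in\mathbb Z/p$, be the simple roots of $\widehat{\mathfrak{sl}}_p$, with $(\alpha_c,\alpha_c)=2$. Their sum $\delta$ lies in the radical of the form.

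Let $R=R_d$ be the quiver Hecke algebra of the cyclic quiver \cite{KL,Rou}, with the sign conventions of \cite{BK}. It has generators $e(\bj)$, $y_a$, $\psi_a$, and it acts faithfully on $\bigoplus_{\bj}k[y_1,\dots,y_d]$. Here $e(\bj)$ is the projection onto the summand $\bj$, the element $y_a$ acts by multiplication, and
\begin{equation}\label{E:poly}
(\psi_af)_{\bj}=\begin{cases}
(s_af_{\bj}-f_{\bj})/(y_a-y_{a+1})&\text{if }j_{a+1}=j_a,\\
(y_{a+1}-y_a)\,s_af_{s_a\bj}&\text{if }j_{a+1}=j_a+1,\\
s_af_{s_a\bj}&\text{otherwise,}
\end{cases}
\end{equation}
where $s_a$ is the transposition $(a,a+1)$. After reduced expressions are chosen, the elements $\psi_wy_1^{b_1}\cdots y_d^{b_d}e(\bj)$ form a basis of $R$.

The algebra is graded, with $\deg y_a=2$ and $\deg\psi_ae(\bj)=-(\alpha_{j_a},\alpha_{j_{a+1}})$. It has an anti-involution that fixes the generators. Every graded simple module is simple as an ungraded module, and a suitable shift of it is self-dual with respect to this anti-involution \cite[\S3.2]{KL}. We write $\dim_v$ for graded dimension.

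\subsection{Divided words}\label{SS:divided} A {\em divided word} $\bj=c_1^{(a_1)}c_2^{(a_2)}\cdots$ is a word cut into {\em blocks}, where $c^{(a)}$ consists of $a$ copies of the letter $c$. Let $\partial_{\bj}=\psi_we(\bj)$, where $w$ is the longest element of $\Sigma_{a_1}\times\Sigma_{a_2}\times\cdots$. For a graded module $N$, let $N_{\bj}$ be the space $\partial_{\bj}N$ with all degrees raised by the length of $w$. The nil-Hecke algebra is a matrix algebra over its centre, so $N\mapsto N_{\bj}$ is exact and
$$\dim_ve(\bj)N=[a_1]![a_2]!\cdots\dim_vN_{\bj},$$
where $[a]!$ is the balanced quantum factorial.

There are three standard kinds of natural maps between these spaces (cf.\ \cite{SW}).
\begin{itemize}
\item A {\em split} $c^{(a+b)}\to c^{(a)}c^{(b)}$ is the inclusion. It has degree $-ab$.
\item A {\em merge} $c^{(a)}c^{(b)}\to c^{(a+b)}$ is multiplication by $\psi_w$, where $w$ interchanges the two blocks. It has degree $-ab$.
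\item A {\em crossing} $c'^{(b)}c^{(a)}\to c^{(a)}c'^{(b)}$, with $c\neq c'$, is again multiplication by such a $\psi_w$. It has degree $-ab(\alpha_c,\alpha_{c'})$.
\end{itemize}
If $S$ is self-dual with form $\langle\,,\rangle$, then $S_{\bj}$ carries the non-degenerate form $(\partial_{\bj}s,\partial_{\bj}s')=\langle s,\partial_{\bj}s'\rangle$. For these forms a split is adjoint to the corresponding merge, and a crossing is adjoint to the reverse crossing.

\subsection{Standard modules} Let $x\in\mathbb N^n$ with $|x|=d$. Its $i$th {\em string} is the word $(0,1,\dots,x_i-1)$, read modulo $p$. Let $\bj_x$ be the concatenation of the strings. A {\em shuffle} is a total ordering of all their letters which preserves the order inside each string. Write $\sh(x,\bj)$ for the number of shuffles that spell the word $\bj$. A {\em divided shuffle} of a divided word is a shuffle spelling that word, taken up to reordering inside the blocks.

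Let $M(x)$ be the $R$-module induced from the one-dimensional $R_{x_1}\otimes\cdots\otimes R_{x_n}$-module $ku$ on which $e(\bj_x)$ acts as $1$ and all $y_a$ and $\psi_a$ act as $0$. It has a basis $\psi_wu$ indexed by the shuffles.

\subsection{Functions on shuffles}\label{SS:functions} From now on $d=2mp+3$ and
$$x^\circ=(p^{2m},1,1,1,0,\dots,0),\qquad M=M(x^\circ).$$
We grade $M$ by placing $u$ in degree $3$. There are $2m$ {\em long} strings $(0,1,\dots,p-1)$, to which we attach variables $t_1,\dots,t_{2m}$. There are three {\em short} strings $(0)$, to which we attach variables $z_1,z_2,z_3$. Let $A=k[t,z]$, with the variables in degree $2$, and let $K$ be its field of fractions.

Let $\mathcal F$ be the space of $K$-valued functions on the set of shuffles. We extend such a function by zero to the orderings that are not shuffles. An element of the polynomial representation can be evaluated at a shuffle: take the component indexed by its word, and replace $y_a$ by the variable of the string containing the $a$th letter. After scalars are extended to $K$, evaluation is onto $\mathcal F$.

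If interchanging the letters in positions $a$ and $a+1$ of a shuffle does not give a shuffle, then these letters are consecutive in one string. The factor $y_{a+1}-y_a$ in \eqref{E:poly} then evaluates to zero. Hence \eqref{E:poly} makes $\mathcal F$ a module for $R\otimes K$.

For a divided word $\bj$, the space $\partial_{\bj}\mathcal F$ consists of the functions on the divided shuffles of $\bj$. The maps of Section~\ref{SS:divided} act as follows, where $y$ runs over the variables in the left block and $y'$ over those in the right block.
\begin{itemize}
\item A merge sums $f/\prod(y'-y)$ over all ways of cutting the merged block in two.
\item A crossing whose {\em result} is $c^{(a)}c'^{(b)}$ multiplies by $\prod(y'-y)$ if $c'=c+1$, and by $1$ otherwise.
\end{itemize}

Let $\Van$ denote the Vandermonde product. Let $\tilde u\in\mathcal F$ have the value $\Van(t)\Van(z)$ at the identity shuffle and the value $0$ elsewhere, and put $\tM=(R\otimes A)\tilde u$. The vector $\tilde u$ is killed by $\psi_a$ whenever $a$ and $a+1$ lie in the same string. So $\tM$ is spanned over $A$ by the elements $\psi_w\tilde u$ indexed by shuffles. These are linearly independent, since their supports are triangular for the Bruhat order. Thus $\tM$ is a graded free $A$-module, with $\tilde u$ in degree $3$, and $\tM\otimes_Ak=M$.

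The group $\Sigma_{2m}$ acts on $\mathcal F$ by permuting the long strings together with the variables $t_i$. This action commutes with $R$.

\begin{lemma}\label{L:stable} The module $\tM$ is stable under $\Sigma_{2m}$.
\end{lemma}

\begin{proof} Let $w$ interchange the positions occupied by the long strings $i$ and $i+1$. The function $\psi_w\tilde u$ is supported on the identity shuffle and on the shuffle in which these two strings are interchanged. Each term in its computation acquires $p$ factors $\pm(t_i-t_{i+1})$ and $p$ such denominators, and only one term reaches the second shuffle. Hence $\psi_w\tilde u=\pm(i,i+1)\tilde u+c\tilde u$ for some $c\in k$, and so $(i,i+1)\tilde u\in\tM$.
\end{proof}

\section{A calculation in the standard module}\label{S:calc}

\subsection{} Put $\bb^{(a)}=1^{(a)}2^{(a)}\cdots(p-1)^{(a)}$, and consider the divided words
\begin{align*}
\bi&=0^{(m+2)}\,\bb^{(m+1)}\,0^{(m)}\,\bb^{(m-1)}\,0^{(1)},\\
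\bw_a&=0^{(2m-a)}\,\bb^{(2m-a)}\,0^{(a)}\,\bb^{(a)}\,0^{(3)}\qquad(0\leq a\leq m).
\end{align*}
We call the five displayed factors of each word its {\em phases}. In a divided shuffle of one of these words, all non-zero letters of a long string lie in the same phase. We say that a long string has {\em type} $(f,f')$ if its letter $0$ is in phase $f$ and its other letters are in phase $f'$. The type of a short string is the phase of its letter.

In a divided shuffle of $\bw_a$, the long strings have type $(1,2)$ or $(3,4)$, and the short strings have type $5$.

In a divided shuffle of $\bi$, there is a set $I$ of $m+1$ strings of type $(1,2)$. Exactly one further string $o$ has a letter in phase $1$, and one short string $\kappa$ has type $5$. There are two cases.
\begin{itemize}
\item If $o$ is long, then it has type $(1,4)$. The remaining long strings form a set $J$ of $m-2$ strings of type $(3,4)$, and the other two short strings have type $3$. We denote this divided shuffle by $(I,o,J,\kappa)$.
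\item If $o$ is short, then $m-1$ long strings have type $(3,4)$, and the short strings have types $1$, $3$, $5$ in some order.
\end{itemize}

\begin{lemma}\label{L:degrees} The space $M_{\bw_a}$ is concentrated in degree $0$, and $\dim M_{\bw_0}=1$. Moreover,
$$\dim_vM_{\bi}=v^{-1}+(2m+2)v+(\text{terms of degree at least }3).$$
\end{lemma}

\begin{proof} Consider the pairs of letters $(c,c')$ in which $c$ belongs to an earlier string than $c'$. The degree of $\psi_wu$ is $3-\sum(\alpha_c,\alpha_{c'})$, summed over the pairs whose order is reversed. When we sum over the orderings inside the blocks and divide by the quantum factorials, a pair lying in a single block is counted with weight $\frac12$. The sum of $(\alpha_c,\alpha_{c'})$ over all pairs is $6$, because $\delta$ is in the radical. Hence each divided shuffle contributes one monomial to the graded dimension, of degree
$$\tfrac12\sum(\alpha_c,\alpha_{c'})\,\sgn(\text{block of }c'-\text{block of }c).$$

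Let $\beta=\delta-\alpha_0$, so that $(\beta,\beta)=2$ and $(\alpha_0,\beta)=-2$. For two long strings whose non-zero letters lie in the same phase, the terms coming from these letters cancel. So the contribution of a pair of strings depends only on their types, and it is antisymmetric. In the following table the row is the type of the earlier string.
$$\begin{array}{c|rrr|rrr}
 &(1,2)&(1,4)&(3,4)&1&3&5\\ \hline
(1,2)&0&1&0&1&0&0\\
(1,4)&-1&0&1&1&2&0\\
(3,4)&0&-1&0&0&1&0
\end{array}$$
Two short strings, of types $f$ and $f'$ in this order, contribute $\sgn(f'-f)$. The assertions about $\bw_a$ follow at once.

For $(I,o,J,\kappa)$, put $\nu=\#\{i\in I:i<o\}+\#\{j\in J:j>o\}$. The pairs of long strings contribute $2\nu-(2m-1)$, the mixed pairs contribute $2m$, and the pairs of short strings contribute $2\kappa-4$. The degree is therefore $2\nu+2\kappa-3$. There is one triple $(I,o,J)$ with $\nu=0$, and there are $(m-1)+(m+2)$ triples with $\nu=1$. This gives one divided shuffle of degree $-1$ and $2m+2$ of degree $1$. If $o$ is short, the degree is at least $2m-3\geq3$.
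\end{proof}

\subsection{} In the formulas below, the sign $\pm$ never depends on the shuffle. For sets $I,J$ of long strings and for $\kappa\in\{1,2,3\}$, put
$$\pi(I,J)=\prod_{i\in I,\,j\in J}(t_i-t_j),\qquad q_\kappa(t)=\prod_{b\neq\kappa}(t-z_b).$$

Starting from $\tilde u$, sort the letters of the long strings into increasing order without crossing equal letters. This produces the factor $\pm\Van(t)^{p-1}$. Applying $\partial_{\bw_0}$ then divides by $\pm\Van(t)^p\Van(z)$. The result is a basis vector of lowest degree in $e(\bw_0)\tM$. Hence
$$\tM_{\bw_0}=A\mathbf 1,$$
where $\mathbf 1$ is the function with value $1$ at the unique divided shuffle of $\bw_0$. It has degree $0$ and is fixed by $\Sigma_{2m}$.

Define a natural map $\xi:N_{\bw_0}\to N_{\bi}$ in three steps.
\begin{itemize}
\item[(i)] Split $0^{(2m)}$ into $0^{(m+2)}0^{(m-2)}$, each $c^{(2m)}$ with $c\neq0$ into $c^{(m+1)}c^{(m-1)}$, and $0^{(3)}$ into $0^{(2)}0^{(1)}$.
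\item[(ii)] Cross blocks, each pair at most once, to reach $0^{(m+2)}\bb^{(m+1)}0^{(m-2)}0^{(2)}\bb^{(m-1)}0^{(1)}$.
\item[(iii)] Merge $0^{(m-2)}0^{(2)}$.
\end{itemize}
Let $\xi^*:N_{\bi}\to N_{\bw_0}$ be the composite of the adjoint maps in the reverse order. Both $\xi$ and $\xi^*$ have degree
$$-(m^2-4)-(p-1)(m^2-1)-2+(p-2)(m^2-1)+2(m-2)(m+1)+4(m-1)-2(m-2)=-1.$$

\begin{lemma}\label{L:xi} The function $\xi\mathbf 1$ vanishes when $o$ is short, and
$$(\xi\mathbf 1)(I,o,J,\kappa)=\pm\,\pi(I,J)\,q_\kappa(t_o).$$
For any $K$-valued function $g$ of $(I,o,J,\kappa)$,
\begin{equation}\label{E:pairing}
\xi^*(g\cdot\xi\mathbf 1)=\pm\sum_{(I,o,J,\kappa)}\frac{g(I,o,J,\kappa)\;q_\kappa(t_o)^2\prod_{j\in J}q_\kappa(t_j)}{q_\kappa(z_\kappa)\prod_{l\neq o}(t_o-t_l)}\;\mathbf 1 .
\end{equation}
\end{lemma}

\begin{proof} In the shuffle of $\bw_0$ the first block consists of the long strings and the last block of the short ones. This gives the vanishing, and it shows that only one term of the merge in (iii) is non-zero.

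Put $J'=J\cup\{o\}$. Up to sign, the crossings in (ii) contribute $\pi(I,J)$, when $(p-1)^{(m+1)}$ passes $0^{(m-2)}$, and $\prod_{j\in J'}q_\kappa(t_j)$, when $0^{(2)}$ passes $1^{(m-1)}$. The merge divides by $\prod_{j\in J}q_\kappa(t_j)$. This proves the formula for $\xi\mathbf 1$.

In $\xi^*$, up to sign, the crossings contribute
\begin{itemize}
\item $\prod_{j\in J'}q_\kappa(t_j)$, when $0^{(2)}$ passes $(p-1)^{(m-1)}$;
\item $\pi(I,J)$, when $0^{(m-2)}$ passes $1^{(m+1)}$;
\item $\pi(I,J')$, when $c^{(m-1)}$ passes $(c+1)^{(m+1)}$, for each of $c=1,\dots,p-2$.
\end{itemize}
The merges divide by $\pi(I\cup\{o\},J)\,\pi(I,J')^{p-1}q_\kappa(z_\kappa)$. The terms of the merges that come from shuffles of $\bi$ are indexed by the $(I,o,J,\kappa)$. Multiplying by the value of $g\cdot\xi\mathbf 1$ gives \eqref{E:pairing}.
\end{proof}

\subsection{} We can now describe $\xi^*$ on the part of $\tM_{\bi}$ of degree one. For $1\leq j\leq 2m$, let
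$$g_j(I,o,J,\kappa)=\begin{cases}t_j-t_o&\text{if }j\in J,\\0&\text{otherwise.}\end{cases}$$

\begin{proposition}\label{P:degreeone} \
\begin{itemize}
\item[(a)] The degree $-1$ part of $\tM_{\bi}$ is spanned by $\xi\mathbf 1$.
\item[(b)] The degree $1$ part of $\tM_{\bi}$ consists of the functions $g\cdot\xi\mathbf 1$ with
$$g=l+c\,z_\kappa+c'\,t_o+\sum_{j=1}^{2m}c_jg_j,$$
where $l\in A$ is a linear form and $c,c',c_j\in k$. The function $g\cdot\xi\mathbf 1$ determines $l$, $c$, $c'$ and the $c_j$.
\item[(c)] For such a $g$ we have $\xi^*(g\cdot\xi\mathbf 1)=\pm(c_1+\cdots+c_{2m})\mathbf 1$.
\end{itemize}
\end{proposition}

\begin{proof} (a) By Lemma~\ref{L:degrees} this part is one-dimensional, and $\xi\mathbf 1\neq0$.

(b) Multiplication by $z_\kappa$ is the action of $y_d$. Multiplication by $t_o$ is the action of the sum of the $y_a$ in the first block minus the sum of those in the second block. Both therefore preserve $\tM_{\bi}$.

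Next we show that $g_j\cdot\xi\mathbf 1\in\tM_{\bi}$. By Lemma~\ref{L:stable} we may take $j=2m$. Sort and merge as in the construction of $\mathbf 1$, but leave string $j$ alone. This gives an element of $\tM$ for the divided word
$$0^{(2m-1)}\,\bb^{(2m-1)}\,0^{(1)}\,\bb^{(1)}\,0^{(3)}.$$
It is supported on the divided shuffle in which string $j$ occupies $0^{(1)}\bb^{(1)}$, and its value there is $\pm\prod_{l\neq j}(t_l-t_j)$.

Split $0^{(2m-1)}$ into $0^{(m+2)}0^{(m-3)}$, each $c^{(2m-1)}$ with $c\neq0$ into $c^{(m+1)}c^{(m-2)}$, and $0^{(3)}$ into $0^{(2)}0^{(1)}$. Cross blocks to reach
$$0^{(m+2)}\,\bb^{(m+1)}\,[0^{(m-3)}0^{(1)}0^{(2)}]\,[1^{(m-2)}1^{(1)}]\cdots[(p-1)^{(m-2)}(p-1)^{(1)}]\,0^{(1)},$$
and merge inside each bracket. The result vanishes unless $o$ is long and $j\in J$. In that case put $J_0=J\setminus\{j\}$. Up to sign, the crossings contribute
$$\pi(I,J_0)\;\pi(J_0\cup\{o\},\{j\})^{p-1}\;q_\kappa(t_o)\prod_{l\in J}q_\kappa(t_l),$$
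and the merges divide by
$$\pi(J_0\cup\{o\},\{j\})^{p-1}\;\pi(J_0,\{j\})\prod_{l\in J}q_\kappa(t_l).$$
The value is thus $\pm(t_j-t_o)\pi(I,J)q_\kappa(t_o)$, as required. This element is homogeneous, and it has degree $1$ because $g_j$ is linear.

Suppose that $g=0$. Varying $\kappa$ gives $c=0$. Fix $j\neq o$, and compare the coefficient of $t_j$ when $j\in J$ with its coefficient when $j\in I$. This gives $c_j=0$. Varying $o$ then gives $c'=0$ and $l=0$. So the functions listed form a space of dimension $(2m+3)+(2m+2)$. By Lemma~\ref{L:degrees} and the freeness of $\tM$, this is the dimension of the degree $1$ part of $\tM_{\bi}$.

(c) Since $\xi^*\xi\mathbf 1$ has degree $-2$, it is zero, and the term $l$ contributes nothing. For the other terms the sum in \eqref{E:pairing} has degree $0$. It is therefore a constant, which we compute by putting $t=0$.

Fix $\kappa$ and write $q_\kappa(t)=q(t)=t^2-\sigma_1t+\sigma_2$. Let $e_b$ denote the $b$th elementary symmetric function. For $a$ variables $t_l$ and $\varepsilon\in\{0,1\}$, consider
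$$\Phi(a,b,\varepsilon)=\sum_o\frac{t_o^\varepsilon\,q(t_o)^2\,e_b(q(t_l):l\neq o)}{\prod_{l\neq o}(t_o-t_l)}.$$
We have $e_b(q(t_l):l\neq o)=\sum_i(-q(t_o))^ie_{b-i}(q(t_l):\text{all }l)$. For a polynomial $F$, the divided difference $\sum_oF(t_o)/\prod_{l\neq o}(t_o-t_l)$ is a polynomial whose value at $t=0$ is the coefficient $[t^{a-1}]F$. Hence $\Phi$ is a polynomial, and
$$\Phi(a,b,\varepsilon)\big|_{t=0}=\sum_{i=0}^b(-1)^i\binom{a}{b-i}\sigma_2^{\,b-i}\;[t^{a-1-\varepsilon}]\,q(t)^{i+2}.$$
As $q^{i+2}$ is monic of degree $2i+4$, we obtain at $t=0$
\begin{align*}
\Phi(2m,m-2,0)&=(-1)^{m-1}m\sigma_1,\\
\Phi(2m,m-2,1)&=(-1)^m\Big(\tbinom m2\sigma_1^2+m\sigma_2-2m\sigma_2\Big),\\
\Phi(2m-1,m-3,0)&=(-1)^{m-1}.
\end{align*}
The first two expressions vanish in $k$. They give the contributions of $g=z_\kappa$ and of $g=t_o$, which are therefore zero.

For $g=g_j$, the sum over $(I,o,J)$ in \eqref{E:pairing} is $-q_\kappa(t_j)\Phi(2m-1,m-3,0)/q_\kappa(z_\kappa)$, with $\Phi$ taken in the variables other than $t_j$. So the whole sum equals $(-1)^m\sum_\kappa q_\kappa(0)/q_\kappa(z_\kappa)$. This is $(-1)^m$, by Lagrange interpolation.
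\end{proof}

\subsection{} The following theorem is all that will be needed from this section.

\begin{theorem}\label{T:KLR} \
\begin{itemize}
\item[(a)] We have $e(\bw_0)\,R\,e(\bi)\,M\neq0$.
\item[(b)] Let $S$ be a composition factor of $M$ with $e(\bi)S\neq0$. If $e(\bw_a)S\neq0$ for some $a$, then $[M:S]=1$.
\item[(c)] No composition factor $S$ of $M$ has both $e(\bi)S\neq0$ and $e(\bw_0)S\neq0$.
\end{itemize}
\end{theorem}

\begin{proof} We use the same symbol for $\mathbf 1$ and for its image in $M$, which is non-zero.

(a) By Proposition~\ref{P:degreeone}(c), $\xi^*(g_1\cdot\xi\mathbf 1)=\pm\mathbf 1$.

(b) Grade $S$ so that it is self-dual. Then $\dim_vS_{\bw_a}$ and $\dim_vS_{\bi}$ are invariant under $v\mapsto v^{-1}$. Since $M_{\bw_a}$ is concentrated in degree $0$, every copy of $S$ occurs in $M$ without a shift. Lemma~\ref{L:degrees} now shows that $S_{\bi}$ lies in degrees $\pm1$ and is non-zero in degree $-1$. The degree $-1$ part of $M_{\bi}$ is one-dimensional, so $[M:S]=1$.

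(c) Suppose that $S$ is such a factor, graded as in (b). As $M_{\bw_0}=k\mathbf 1$, the module $S$ is the only composition factor with $S_{\bw_0}\neq0$. It is therefore a graded quotient of the submodule $R\mathbf 1$ of $M$. By the proof of (b), $S_{\bi}$ is non-zero in degree $-1$. By Proposition~\ref{P:degreeone}(a), this part is spanned by the image of $\xi\mathbf 1$. So $\xi$ is non-zero on $S$, and hence so is its adjoint $\xi^*$.

It follows that there is a homogeneous element $\theta\in\partial_{\bi}R$ such that $\theta\mathbf 1\in M_{\bi}$ has degree $1$ and $\xi^*\theta\mathbf 1\neq0$. Now compute $\theta\mathbf 1$ in $\tM$, and write it as $g\cdot\xi\mathbf 1$ by Proposition~\ref{P:degreeone}(b). It is fixed by $\Sigma_{2m}$, because $\mathbf 1$ is fixed and the action commutes with $R$. The group permutes the $g_j$, so all the coefficients $c_j$ are equal. Proposition~\ref{P:degreeone}(c) gives $\xi^*\theta\mathbf 1=\pm2mc_1\mathbf 1=0$, a contradiction.
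\end{proof}

\section{The Tilting Module Conjecture}\label{S:tilting}

\subsection{} Choose $n\geq2m+3$ with $n\equiv1\pmod p$, and let $Y=\St\otimes V^{\otimes d}$. This is a tilting module which is projective over $G_1T$. Number its tensor factors $0,1,\dots,d$. Let $\Omega_{ba}$ be the operator $\sum_{i,j}E_{ij}\otimes E_{ji}$ acting on the factors $b$ and $a$, and put $X_a=\sum_{b<a}\Omega_{ba}$.

The operators $X_a$ and the place permutations $s_a$ generate a subalgebra of $\End_G(Y)$. By \cite{BK}, this subalgebra is a quotient of $R$. The element $e(\bj)$ projects onto the generalized eigenspace on which each $X_a$ has eigenvalue $j_a$, and $y_a$ is the nilpotent part of $X_a$. The element $\psi_a$ lies in the subalgebra generated by $s_a$ and $X_1,\dots,X_d$.

The proof of the next lemma is Evseev's argument \cite{Ev}; see also \cite[\S7]{MNSS}.

\begin{lemma}\label{L:full} The map $R\to\End_G(Y)$ is surjective.
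\end{lemma}

\begin{proof} The partition $(p-1)\rho$ is a $p$-core. Let $D$ be its size, and let $\alpha$ be its content, that is, the sum of the $\alpha_c$ over the residues $c$ of its boxes. Let $e\in k\Sigma_D$ be its block idempotent. Then $ek\Sigma_D\cong\End_k(F)$ for a simple module $F$, and $eV^{\otimes D}\cong F\otimes\St$. So $eV^{\otimes(D+d)}\cong F\otimes Y$, and the $(D+a)$th Jucys--Murphy element acts as $1\otimes X_a$.

By Schur--Weyl duality \cite{dCP}, the algebra $ek\Sigma_{D+d}e$ maps onto $\End_k(F)\otimes\End_G(Y)$. By \cite{BK}, $k\Sigma_{D+d}$ is a quotient of $R_{D+d}$, in which $e(\bj)\neq0$ only if $\bj$ is the residue sequence of a standard tableau. It suffices to show that $ek\Sigma_{D+d}e$ lies in the image of $R_D\otimes R_d$.

By the basis theorem, it is spanned over this image, on the two sides, by elements $e\psi_we(\bj)e$ where $w$ is a minimal double coset representative for $\Sigma_D\times\Sigma_d$. Such a $w$ interchanges the intervals $(D-b,D]$ and $(D,D+b]$, for some $b\geq0$. Suppose that $b>0$ and that the element is non-zero. Then the two corresponding parts of $\bj$ have the same content $\gamma\neq0$, and $\alpha\pm\gamma$ are both contents of partitions.

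A partition of content $\beta$ has $p$-weight $\operatorname{wt}(\beta)=(\Lambda_0,\beta)-\frac12(\beta,\beta)\geq0$, and $\operatorname{wt}(\alpha)=0$. Thus
$$0\leq\operatorname{wt}(\alpha+\gamma)+\operatorname{wt}(\alpha-\gamma)=-(\gamma,\gamma).$$
This forces $\gamma=c\delta$ with $c>0$. But then $\operatorname{wt}(\alpha-\gamma)=-c<0$, which is impossible.
\end{proof}

\subsection{} For $x\in X$ and a $G_1T$-module $P$, put
$$D_x(P)=(P/\mathfrak n^-P)_{(p-1)\rho+x}.$$
If $P$ is projective, then $\dim D_x(P)$ is the coefficient of $e^x$ in $\ch P/\ch\St$. The following is a version for $G_1T$ of a result of Arakawa and Suzuki \cite{AS}.

\begin{lemma}\label{L:AS} For $x\in\mathbb N^n$ with $|x|=d$, there is an isomorphism of $R$-modules $D_x(Y)\cong M(x)$. Consequently, for every word $\bj$,
\begin{equation}\label{E:char}
\ch e(\bj)Y=\ch\St\cdot\sum_x\sh(x,\bj)\,e^x .
\end{equation}
\end{lemma}

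\begin{proof} Let $v^+$ be a highest weight vector of $\St$. Since $\St$ is free of rank one over the restricted enveloping algebra of $\mathfrak n^-$, the space $v^+\otimes V^{\otimes d}$ maps isomorphically onto $Y/\mathfrak n^-Y$. So $D_x(Y)$ has the same dimension as $M(x)$, and it is generated over $\Sigma_d$ by the class $\bar u$ of $v^+\otimes v_1^{\otimes x_1}\otimes\cdots\otimes v_n^{\otimes x_n}$.

Suppose that position $a$ holds the $c$th copy of $v_i$. For $l<i$ we have $E_{il}v^+\otimes w\equiv-v^+\otimes E_{il}w$ modulo $\mathfrak n^-Y$. This gives
$$\Omega_{0a}\bar u=\big((p-1)(n-i)-(i-1)\big)\bar u-\sum_b(b,a)\bar u,$$
where $b$ runs over the positions holding some $v_l$ with $l<i$. Adding the $\Omega_{ba}=(b,a)$ for $1\leq b<a$, we find $X_a\bar u=(c-n)\bar u=(c-1)\bar u$. Hence $e(\bj_x)\bar u=\bar u$ and $y_a\bar u=0$.

If $a$ and $a+1$ lie in the same string, then $s_a\bar u=\bar u$, so $\psi_a\bar u$ is a multiple of $\bar u$. It also lies in the word space for $s_a\bj_x\neq\bj_x$, so it is zero. We obtain a surjection $M(x)\to D_x(Y)$, which is an isomorphism by dimensions.
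\end{proof}

\subsection{} We now apply Theorem~\ref{T:KLR} to the tilting module $e(\bi)Y$. Put $\mu^\circ=\omega_{2m}$ and $D=D_{x^\circ}$, so that $D(Y)\cong M$. By Lemma~\ref{L:minuscule}, $Q[\omega_3+p\mu]\cong\St\otimes\Lambda^3V\otimes p\mu$. Comparing weights modulo $p$ shows that
\begin{equation}\label{E:DQ}
\dim D(Q[\omega_3+p\mu])=\begin{cases}1&\text{if }\mu=\mu^\circ,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{P:summands} \
\begin{itemize}
\item[(a)] The module $Q[\omega_3+p\mu^\circ]$ is a $G_1T$-summand of $e(\bi)Y$.
\item[(b)] If $T[x]$ is a $G$-summand of $e(\bi)Y$, then $x$ is a partition with $x_1\leq2p+1$ and $x\not\equiv\omega_3\pmod{pX}$.
\end{itemize}
\end{proposition}

\begin{proof} (a) Let $\bj$ be either $\bw_0$ or $\bj_{x^\circ}$. It consists of a word $\bj'$, in which all letters occur equally often, followed by three zeros. In a shuffle spelling $\bj'$, the number of letters $0$ minus the number of letters $p-1$ counts the strings whose length is not divisible by $p$. So there are no such strings. The last three zeros then extend three different strings. By \eqref{E:char}, $\ch e(\bj)Y$ is a sum of characters $\ch\St\cdot\ch\Lambda^3V\cdot e^{p\mu}$. Thus $e(\bj)Y$ is a direct sum of $G_1T$-modules $Q[\omega_3+p\mu]$.

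The module $M$ is generated by $e(\bj_{x^\circ})M$. So Theorem~\ref{T:KLR}(a) provides homomorphisms
$$e(\bj_{x^\circ})Y\longrightarrow e(\bi)Y\longrightarrow e(\bw_0)Y$$
whose composite is not killed by $D$. By \eqref{E:DQ}, some component of the composite is an endomorphism of $Q[\omega_3+p\mu^\circ]$ which is non-zero on the line $D(Q[\omega_3+p\mu^\circ])$. This endomorphism is not nilpotent, so it is an automorphism. It factors through $e(\bi)Y$, which proves (a).

(b) In any shuffle, the letters of a block come from different strings. So if $\bj$ has blocks of sizes $a_1,a_2,\dots$, then every $x$ occurring in \eqref{E:char} lies in $\mathbb N^n$ and satisfies $x\leq\omega_{a_1}+\omega_{a_2}+\cdots$. The word $\bi$ has $2p+1$ blocks, which gives the bound on $x_1$.

For $\bj=\bw_a$, the upper bound is $\omega_3+p\sigma_a$ with $\sigma_a=\omega_{2m-a}+\omega_a$. It is attained by filling each block from the first strings. Hence $T[\omega_3+p\sigma_a]$ is a summand of $e(\bw_a)Y$.

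Suppose now that $T[x]$ is a summand of $e(\bi)Y$ and that $x=\omega_3+p\sigma$. Then $\sigma$ is a partition of $2m$ with $\sigma_1\leq2$, so $\sigma=\sigma_a$ for some $a$. Let $S$ be the simple $\End_G(Y)$-module corresponding to the summand $T[x]$. For each idempotent $f$, the dimension of $fS$ is the multiplicity of $T[x]$ in $fY$. In particular $e(\bi)S\neq0$ and $e(\bw_a)S\neq0$.

By Lemma~\ref{L:full}, $S$ is a simple $R$-module. Applying to $M=D(Y)$ a projection of $Y$ onto $T[x]$, and using \eqref{E:donkin} and \eqref{E:DQ}, we get
$$[M:S]=\dim D(T[x])=\dim T(\sigma_a)_{\mu^\circ}.$$
The right-hand side is at least the number of standard tableaux of shape $\sigma_a$. This number is positive, and it exceeds $1$ if $a>0$. So Theorem~\ref{T:KLR}(b) forces $a=0$, and this contradicts Theorem~\ref{T:KLR}(c).
\end{proof}

\begin{theorem}\label{T:key} For $GL_{2m}$ there is a partition $x$ such that
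$$x_1\leq2p+1,\qquad x\not\equiv\omega_3\pmod{pX},\qquad \mult(x,\omega_3+p\omega_{2m})>0.$$
\end{theorem}

\begin{proof} By Proposition~\ref{P:summands}, some indecomposable summand $T[x]$ of $e(\bi)Y$ has these three properties for $GL_n$. Since $\omega_3+p\omega_{2m}\leq x$, the partition $x$ has at most $2m$ non-zero parts. Now apply Lemma~\ref{L:levi} to the first $2m$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:TMC}] Let $n\geq2m$, and extend the partition $x$ of Theorem~\ref{T:key} by zeros. By Lemma~\ref{L:levi}, $Q[\omega_3+p\omega_{2m}]$ is a summand of $T[x]$. Write $x=x'+p\sigma$ with $x'$ restricted. If $T[x']$ were indecomposable over $G_1$, then by \eqref{E:donkin} every $G_1T$-summand $Q[y]$ of $T[x]$ would have $y\equiv x\pmod{pX}$. This is not so.
\end{proof}

\section{Donkin's Conjecture}\label{S:donkin}

\subsection{} We now prove the main theorem. Let $n\geq n_p$, and put
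$$b=\tfrac12n_p-m,\qquad s=b+3=s_p.$$
Let $Q=\St\otimes\Lambda^sV$, and let $L=L((p-1)\rho+w_0\omega_s)$ be its $G_1$-socle (Lemma~\ref{L:minuscule}). Over $SL_n$, the dual of $L$ has highest weight $(p-1)\rho-\omega_s$.

With $x$ as in Theorem~\ref{T:key}, define a partition $\tilde x$ and a tilting module $P$ by
$$\tilde x=((2p+1)^b,x_1,\dots,x_{2m},0,\dots,0),\qquad P=T[\tilde x].$$
Then $\tilde x\not\equiv\omega_s\pmod{pX}$. Recall that $\tau_{2m}=(2^b,1^{2m})$. The weights $\tilde x$ and $\omega_s+p\tau_{2m}$ agree outside the coordinates $b+1,\dots,b+2m$, so Lemma~\ref{L:levi} gives
\begin{equation}\label{E:multbig}
\mult(\tilde x,\omega_s+p\tau_{2m})>0.
\end{equation}
Consider the $G$-modules
$$N=\Hom_{G_1}(L,P)^{(-1)},\qquad H=\Hom_{G_1}(Q,P)^{(-1)},\qquad H'=\big(\Hom_{G_1}(P,Q)^{(-1)}\big)^*.$$
The modules $P$ and $Q$ are injective over $G_1$. So restriction to $L\subseteq Q$ gives a surjection $H\to N$, and restriction to $L\otimes N^{(1)}\subseteq P$ gives, after dualizing, an injection $N\to H'$.

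\begin{lemma}\label{L:inC} The modules $H$, $H'$ and $N$ belong to $\mathcal C$, and $\tau_{2m}$ is a weight of $N$.
\end{lemma}

\begin{proof} The dimensions of $H_\mu$ and $H'_\mu$ both equal the multiplicity of $\St\otimes p\mu$ as a $G_1T$-summand of $P\otimes(\Lambda^sV)^*$. As $P$ is a summand of $\St\otimes T(\tilde x)$, this is non-zero only if $p\mu$ is a weight of $T(\tilde x)\otimes(\Lambda^sV)^*$. The coordinates of such a weight lie between $-1$ and $2p+1$, and their sum is $pn_p$. Thus $H$ and $H'$ lie in $\mathcal C$, and hence so does $N$. Finally, $\dim N_\mu=\mult(\tilde x,\omega_s+p\mu)$, so the last claim is \eqref{E:multbig}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}] Suppose that $\St\otimes L^*$ has a good filtration. It is self-dual under contravariant duality, so it is tilting.

The module $P$ is a summand of $\St\otimes T(\tilde x)$, and $\St$ is a summand of $\St^*\otimes\St\otimes\St$. Therefore $N=((L^*\otimes P)^{G_1})^{(-1)}$ is a summand of
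$$\Hom_{G_1}\big(\St,\;(\St\otimes L^*)\otimes\St\otimes T(\tilde x)\big)^{(-1)}.$$
By Section~\ref{SS:St}, it follows that $N$ is tilting. By Lemma~\ref{L:inC}, $N$ has a summand $U\cong T(\tau_c)$ with $\tau_c\geq\tau_{2m}$, that is, with $c\leq2m$. By Proposition~\ref{P:twocol}, $U$ is projective and injective in $\mathcal C$.

By projectivity, the inclusion $U\to N$ lifts to $H$. The lift corresponds to a $G$-homomorphism
$$f:Q\otimes U^{(1)}\to P$$
whose restriction to $L\otimes U^{(1)}$ is the inclusion into $L\otimes N^{(1)}\subseteq P$. By injectivity, the projection $N\to U$ extends to $H'$. The extension corresponds to a $G$-homomorphism
$$g:P\to Q\otimes U^{(1)}$$
whose restriction to $L\otimes N^{(1)}$ is the projection onto $L\otimes U^{(1)}$.

Thus $gf$ is the identity on the $G_1$-socle of $Q\otimes U^{(1)}$, and so it is an automorphism. Since $P$ is indecomposable, $P\cong Q\otimes U^{(1)}$. Comparing highest weights gives $\tilde x=\omega_s+p\tau_c$, which contradicts $\tilde x\not\equiv\omega_s\pmod{pX}$.
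\end{proof}

\subsection{Other groups}\label{SS:other} Finally, we return to simple, simply connected groups and to arbitrary $r$.

\begin{corollary}\label{C:classical} Let $G$ be of type $A_{n-1}$, $B_n$, $C_n$ or $D_n$ with $n\geq n_p$, and let $r\geq1$. Then there is a weight $\lambda\in X_r$ such that $\St_r\otimes L(\lambda)$ has no good filtration.
\end{corollary}

\begin{proof} The group $G$ has a Levi subgroup with derived group $SL_n$. Choose $\lambda'\in X_1$ which restricts to the weight of Theorem~\ref{T:main}. Truncation to this Levi subgroup at the highest weight preserves good filtrations, and it takes $\St_1\otimes L(\lambda')$ to the corresponding tensor product for $SL_n$ \cite[\S2.2]{BNPS2}. So $\St_1\otimes L(\lambda')$ has no good filtration.

Put $\lambda=p^{r-1}\lambda'\in X_r$. By Steinberg's tensor product theorem,
$$\St_r\otimes L(\lambda)\cong\St_{r-1}\otimes(\St_1\otimes L(\lambda'))^{(r-1)}.$$
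The functor $M\mapsto\St_{r-1}\otimes M^{(r-1)}$ is an equivalence onto a sum of blocks, and it matches the induced modules on the two sides \cite[II.3.19, II.10.5]{Jan}. Hence this module has no good filtration either.
\end{proof}

The Tilting Module Conjecture passes to Levi subgroups \cite[\S2.6]{BNPS2}. So Theorem~\ref{T:TMC} shows that it fails for every group with a Levi subgroup of type $A_{2m-1}$. This covers the types $B_n$, $C_n$ and $D_n$ with $n\geq2p$ for every odd prime $p$, and the types $E_6$, $E_7$ and $E_8$ for $p=3$.

\end{document}
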